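# Gravitational Instantons Asymptotic to Calabi–Yau Compactifications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complete Ricci-flat manifolds that are asymptotic to a product $\mathbb R^d\times X$, where $X$ is closed and simply connected, and that are not products themselves. Every dimension $d\ge5$ occurs. The fibre $X$ is a K3 surface or a Calabi–Yau threefold with holonomy $SU(3)$, equipped with a suitable Ricci-flat metric. The construction also applies to Enriques surfaces. The resulting metrics have full holonomy and an $O(d)$-symmetry, and their equators are vacuum initial data of mass zero. Thus a topology-changing instanton of a Kaluza–Klein vacuum does not require a non-contractible circle in the internal space.

*Subj. Class.:* Differential Geometry.

**Contents**

0. Introduction
1. The Einstein equation in the Bianchi gauge
2. The Lichnerowicz operator of the Schwarzschild instanton
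3. Calabi–Yau manifolds containing a short circle
4. An estimate on the product $\mathbb R^d\times X$
5. Construction of the instantons
6. References

## 0. Introduction

Let $(X,g_X)$ be a closed Ricci-flat manifold and consider the Kaluza–Klein vacuum
$$N=\mathbb R^d\times X,\qquad g_N=|dx|^2+g_X .$$
By an *instanton* of $N$ we mean a complete Ricci-flat manifold $(M,\tilde g)$, not isometric to $N$, that coincides with $N$ outside a compact set and satisfies
$$|\nabla^j(\tilde g-g_N)|=O(|x|^{2-d}),\qquad j\ge0. \tag{0.1}$$
For $X=S^1$ the Riemannian Schwarzschild metric is an instanton, and Witten [19] deduced from it the instability of the Kaluza–Klein vacuum. Products and quotients of his solution give instantons for many spaces $X$ with infinite fundamental group (see [1], [13]).

This leaves the question whether an instanton can exist when $\pi_1(X)$ is finite, and in particular when $X$ is a simply connected Calabi–Yau manifold. Such a manifold has no Killing field and is linearly stable [8], and the positive mass theorem holds for spin manifolds with these asymptotics [6] (see [7] for the role of the spin structure). Decays of Calabi–Yau compactifications have been studied in the physics literature with the help of a postulated end-of-the-world defect [12]. We know of no earlier smooth solution of the vacuum equations.

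We answer the question affirmatively for every $d\ge5$. We prove that instantons with holonomy $SO(d+\dim X)$ exist for certain Ricci-flat metrics on a K3 surface, on an Enriques surface and on a simply connected Calabi–Yau threefold (Theorem 5.3). This covers K3 compactifications in total dimensions 10 and 11, and Calabi–Yau compactifications in total dimension 11.

The idea is that the circle in Witten's solution has to be short but need not be essential. We choose metrics on $X$ that contain a large, almost flat region of the form (ball) $\times\,S^1$ (Theorem 3.2). We then replace a neighbourhood of one circle in $N$ by the Schwarzschild instanton of dimension $\dim N$. A finite group of isometries holds it in place. On a compact manifold the moduli of $X$ would produce obstructions, but here they become fields on $\mathbb R^d$ that decay at infinity.

The same surgery was used by Anderson [2] to produce almost Ricci-flat metrics from flat tori. It also underlies the matched asymptotic expansions for small black holes on a cylinder [14]. The degeneration of K3 metrics that we need is of the kind studied in [5] and [11]. Our analysis of the Schwarzschild metric is the Riemannian counterpart of the stability proof of Kodama and Ishibashi [15], [17].

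## 1. The Einstein equation in the Bianchi gauge

We write $\Delta=\nabla^*\nabla$, denote the Lichnerowicz operator on symmetric 2-tensors by $L_g$, and put $B_gh=-\operatorname{div}h+\frac12d\operatorname{tr}h$. Identifying vector fields with 1-forms, we have
$$2\,Ric'_g(h)=L_gh-\mathcal L_{B_gh}\,g,\qquad B_g(\mathcal L_\xi g)=\Delta\xi-Ric(\xi). \tag{1.1}$$
As in [4], we consider
$$\Phi_g(h):=2\,Ric(g+h)+\mathcal L_\xi(g+h)=2\,Ric(g)+L_gh+Q(h),$$
where $\xi$ is the $(g+h)$-dual of $B_gh$. By (1.1), $Q$ and its differential vanish at $h=0$. The following observation is taken from [10].

**Lemma 1.1.** *Let $\tilde g=g+h$ be a smooth metric on a connected non-compact manifold. If $\Phi_g(h)=0$ and $|\xi|\to0$ at infinity, then $\tilde g$ is Ricci-flat.*

*Proof.* We compute with respect to $\tilde g$. The Bianchi identity and (1.1) give $\Delta\xi=Ric(\xi)$, while $2\,Ric(\xi,\xi)=-\xi(|\xi|^2)$. Hence
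$$\Delta|\xi|^2+\xi(|\xi|^2)=-2|\nabla\xi|^2\le0,$$
and $\xi=0$ by the maximum principle. Q.E.D.

**Lemma 1.2.** *Let $g$ be Ricci-flat on a connected non-compact manifold. If $B_g(\mathcal L_\xi g)=0$ and $|\xi|\to0$ at infinity, then $\xi=0$.*

*Proof.* By (1.1), $\Delta\xi=0$. Thus $|\xi|^2$ is subharmonic. Q.E.D.

We next fix local norms. Suppose that $|\nabla^iRm|\le C_i\rho^{-2-i}$ on a ball about $p$ of radius comparable to $\rho$. Pull all tensors back by $\exp_p$ to the ball of radius $c\rho$, with $c>0$ small and fixed, and put
$$|h|_{j,\rho}(p)=\sum_{i\le j}\rho^i\sup|\nabla^ih|+\rho^{j+1/2}\,[\nabla^jh]_{1/2}.$$
The brackets denote the Hölder seminorm. The interior Schauder estimates hold in these norms with uniform constants, regardless of the injectivity radius. If $|h|_{2,\rho}$ is small, scaling gives
$$\rho^2\,|D^2Q_h(h',h'')|_{0,\rho}\le C\,|h'|_{2,\rho}\,|h''|_{2,\rho}. \tag{1.2}$$
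For $\rho\ge1$ we have
$$|h|_{j,1}\le C|h|_{j,\rho},\qquad |h|_{0,\rho}\le C\rho^{1/2}\sup|h|_{0,1}, \tag{1.3}$$
where the supremum is taken over the ball of radius $c\rho$.

## 2. The Lichnerowicz operator of the Schwarzschild instanton

Let $q\ge7$ and let $\gamma$ be the round metric on $S^q$. The Schwarzschild instanton is $S=\Sigma\times S^q$, with $\Sigma\cong\mathbb R^2$ and
$$g_S=g_\Sigma+r^2\gamma,\qquad g_\Sigma=f\,d\tau^2+\frac{dr^2}{f},\qquad f=1-r^{1-q},\qquad r\ge1 .$$
The coordinate $\tau$ has period $\beta=4\pi/(q-1)$. The metric is smooth, complete and Ricci-flat, and $|\nabla^iRm|=O(r^{-q-1-i})$. Its curvature operator has the eigenvalues $-f''/2$, $-f'/2r$ and $(1-f)/r^2$. In particular, it is invertible at every point.

Denote by $C^j_s$ the Banach space of symmetric 2-tensors with $\sup r^s|h|_{j,r}<\infty$.

**Lemma 2.1.** *For $0<s<q-1$ the operator $\Delta:C^2_s\to C^0_{s+2}$ is an isomorphism.*

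*Proof.* We have
$$\Delta r^{-s}=s\,r^{-s-2}\big(q-1-s+s\,r^{1-q}\big)\ge s(q-1-s)\,r^{-s-2}.$$
By Kato's inequality, the solution of $\Delta h=b$ on $\{r\le r_0\}$ with zero boundary values satisfies $|h|\le Cr^{-s}\sup r^{s+2}|b|$. Let $r_0\to\infty$ and apply the Schauder estimates. Injectivity follows from the maximum principle. Q.E.D.

We need the linearized Einstein equation for perturbations built from scalar spherical harmonics. Denote the covariant derivative on $\Sigma$ by $D$ and put $\Box=\operatorname{tr}D^2$. For any warped product $g_\Sigma+r^2\gamma$, the $\Sigma$-part of the Einstein tensor is
$$E=-\frac qr\,\big(D^2r-\Box r\;g_\Sigma\big)+\frac{q(q-1)}{2r^2}\big(|Dr|^2-1\big)\,g_\Sigma .$$
The mass function $\mu=r^{q-1}(1-|Dr|^2)$ satisfies
$$d\mu=\frac2q\,r^q\,\big(E-(\operatorname{tr}E)\,g_\Sigma\big)(Dr,\cdot). \tag{2.1}$$
Given a symmetric tensor $H$ and a function $F$ on $\Sigma$, a dot will denote the variation under $\dot g_\Sigma=H$, $\dot r=rF$. A prime denotes $\partial_r$.

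**Lemma 2.2.** *Let $Y$ be a spherical harmonic of degree $l\ge2$. Suppose that $h=(H+2Fr^2\gamma)\,Y$ is smooth on $S$, that $Ric'(h)=0$, and that $|h|+r|\nabla h|$ is bounded. Then $h=0$.*

*Proof.* Put
$$\ell=\frac{l(l+q-1)}q>1,\qquad z=r^{1-q},\qquad T=r^{q-2}(H-2Fg_\Sigma).$$
The trace-free spherical part, the mixed part and the $\Sigma$-part of the linearized Einstein equation are (compare [17])
$$\operatorname{tr}T=-2q\,r^{q-2}F,\qquad \operatorname{div}_\Sigma T=0,\qquad \dot E=-\frac{q\ell}2\,r^{-q}\,T. \tag{2.2}$$
Write $T_0=T^\tau_\tau$, $T_1=T^r_r$ and $T_2=T^r_\tau$, and introduce the smooth functions
$$w=\dot\mu/\ell,\qquad P=2r^{q-1}F,\qquad \Psi=w+P .$$
From (2.1) and (2.2) we obtain
$$T_0=w',\qquad T_2=-\partial_\tau w,\qquad T_1=P'-\Psi'-\frac qr\,P. \tag{2.3}$$
The definition of $\mu$ gives $\ell w=(q-1)F+rfT_1-2r^qfF'$. After inserting (2.3), this becomes
$$rf\,\Psi'+\ell\,\Psi=W P,\qquad W:=\ell-1+\frac{q+1}2\,z>0. \tag{2.4}$$

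The radial component of $\operatorname{div}_\Sigma T=0$ and the $rr$-component of the last equation in (2.2) read
$$fT_1'=\frac{f'}2\,(T_0-T_1)+\frac{\partial_\tau^2w}f,$$
$$fT_1'=\frac{\ell-q+1+(q-2)f}r\,T_1+\frac{q-1}r\,F'+\frac{\partial_\tau^2(2w+P)}f .$$
Subtracting them and using $T_0+T_1=-qP/r$, we find
$$\frac rf\,\partial_\tau^2\Psi+(\ell-1+z)\,T_1+\frac{(q-1)z}2\Big(P'+\frac Pr\Big)=0 .$$
We eliminate $T_1$ by (2.3) and then $P$ by (2.4). The result is
$$\mathcal M\Psi:=\Box\Psi+\Big(2+\frac AW\Big)\frac{\langle Dr,D\Psi\rangle}r+\frac{\ell A}{r^2W}\,\Psi=0,\qquad A:=\frac{(q+1)(q-2)}2\,z-q(\ell-1).$$
This is an elliptic equation with smooth coefficients on all of $\Sigma$.

For any exponent $j$ we have
$$\mathcal M(r^j)=r^{j-2}\Big\{j(j+1)f+j(q-1)z+\frac AW\,(jf+\ell)\Big\}.$$
The choice $j=-l$, which corresponds to the deformation of the potential used in [15], yields
$$\mathcal M(r^{-l})=-\frac{l\,z\,r^{-l-2}}W\Big\{\frac{l(q+1)}2\,z+\frac{l-1}q\big(q^2+(3l-2)q+(l-1)^2\big)\Big\}<0 .$$
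Moreover, $r^{2-q}\mathcal M(r^q)\to q(1-\ell)<0$ as $r\to\infty$. For a large constant $C$, the positive function $\Psi_0=Cr^{-l}+r^q$ therefore satisfies $\mathcal M\Psi_0<0$ everywhere.

By assumption $\Psi=O(r^{q-1})$, so $\Psi/\Psi_0\to0$ at infinity. At a positive maximum $c$ of this quotient we would have
$$0\ge\mathcal M(\Psi-c\Psi_0)=-c\,\mathcal M\Psi_0>0 .$$
The same argument applies to $-\Psi$. Hence $\Psi=0$. Now (2.4) and (2.3) give $F=0$ and $T=0$. Q.E.D.

**Lemma 2.3.** *Let $h=H+2Fr^2\gamma$ be smooth, trace-free and divergence-free on $S$. If $Ric'(h)=0$ and $|h|+r|\nabla h|=O(r^{-2})$, then $h=0$.*

*Proof.* Let $J$ be the rotation by $\pi/2$ on $\Sigma$. If $E=0$, the Hessian of $r$ is a multiple of $g_\Sigma$, and $K=J\,Dr$ is a Killing field of the warped product. For $g_S$ we have $K=\partial_\tau$. Linearizing this fact, we obtain
$$\mathcal L_{\partial_\tau}h+\mathcal L_{\dot K}\,g_S=0 .$$
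The first term lies in the kernel of $B$, and $\dot K\to0$ at infinity. By Lemma 1.2, $\dot K=0$ and $h$ does not depend on $\tau$.

Since $h$ is divergence-free, $r^qh^r_\tau$ is constant. It vanishes at $r=1$. Thus
$$h=2af\,d\tau^2+2b\,\frac{dr^2}f+2r\rho\,\gamma$$
with smooth functions $a,b,\rho$ of $r\in[1,\infty)$. Smoothness of $h$ at $r=1$ implies $a(1)=b(1)$. The equation $\dot K=0$ and the definition of $\mu$ give
$$\rho'=a+b,\qquad 2fa=f'\rho-\dot\mu\,r^{1-q}, \tag{2.5}$$
and $\dot\mu$ is constant by (2.1).

At $r=1$ the second equation says that $\dot\mu=(q-1)\rho(1)$. Its derivative at $r=1$, together with $\rho'(1)=2a(1)$, says that $\dot\mu=q\,\rho(1)$. Hence $\rho(1)=\dot\mu=0$. The vector field $\xi=\rho\,\partial_r$ is therefore smooth, and (2.5) means that $h=\mathcal L_\xi g_S$. Since $\xi\to0$ at infinity, Lemma 1.2 applies. Q.E.D.

We can now prove the main result of this section.

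**Theorem 2.4.** *Let $G\subset O(q+1)$ be a compact group fixing no non-zero vector of $\mathbb R^{q+1}$, and let $0<s<q-1$. Then $L_S:C^2_s\to C^0_{s+2}$ is an isomorphism between the subspaces of $G$-invariant tensors.*

*Proof.* The curvature term $L_S-\Delta$ is a compact operator $C^2_s\to C^0_{s+2}$. By Lemma 2.1 it suffices to prove injectivity.

Let $L_Sh=0$. Then $\Delta h\in C^0_q$. Lemma 2.1, the uniqueness of decaying solutions and the Schauder estimates give $\nabla^jh=O(r^{2-q-j})$. The trace and the divergence of $h$ are harmonic and decay, so they vanish. Hence $Ric'(h)=0$.

We expand $h$ in scalar, coclosed vector and transverse trace-free tensor harmonics on $S^q$. Each term has the same properties as $h$. By Lemma 1.2, it is enough to show that each term equals $\mathcal L_\xi g_S$ with $\xi\to0$. The equations for the first two types below are the standard ones (see [17]).

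*Tensor harmonics.* Here $h=\varphi\,r^2Y$ with $l\ge2$, and the equation is
$$r^{-q}\operatorname{div}_\Sigma(r^qD\varphi)=l(l+q-1)\,r^{-2}\varphi .$$
The maximum principle gives $\varphi=0$.

*Vector harmonics.* Let $Y$ be a coclosed eigenform of degree $l\ge1$. After subtracting $\mathcal L_\xi g_S$ with $\xi=O(r^{3-q})$, we may assume that $h=r^2(\alpha\otimes Y+Y\otimes\alpha)$, where $\alpha$ is a 1-form on $\Sigma$. It satisfies $\alpha=O(r^{1-q})$, $d\alpha=O(r^{-q})$ and
$$d^*(r^{q+2}d\alpha)+(l-1)(l+q)\,r^q\alpha=0 .$$
We multiply by $\alpha$ and integrate over $\Sigma$. The boundary term is $O(r^{3-q})$, so $\alpha=0$ if $l\ge2$. If $l=1$, then $\alpha=d\varphi$ with $\varphi=O(r^{2-q})$. In this case the $\gamma$-dual $Y^\sharp$ is a Killing field, and $h=\mathcal L_{\varphi Y^\sharp}g_S$.

*Scalar harmonics.* The case $l=0$ is Lemma 2.3. The terms with $l=1$ form a multiple of the representation $\mathbb R^{q+1}$, so they are absent from a $G$-invariant tensor. Let $l\ge2$. Write the mixed part of $h$ as $\alpha\otimes dY+dY\otimes\alpha$, and its trace-free spherical part as $2r^2\varphi$ times the trace-free Hessian of $Y$. Put
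$$\xi=(\alpha-r^2d\varphi)\,Y+r^2\varphi\,dY=O(r^{3-q}).$$
Then $h-\mathcal L_\xi g_S$ has the form considered in Lemma 2.2, and so it vanishes. Q.E.D.

## 3. Calabi–Yau manifolds containing a short circle

We normalize the circle to have a fixed length $\beta>0$ and let the size $R$ of the remaining directions tend to infinity. From now on, constants denoted by $C$ do not depend on $R$.

**Definition.** A family $(X,g_R)$, $R\ge R_0$, of closed connected Ricci-flat manifolds of dimension $k\ge4$ is *admissible with period $\beta$* if the following conditions hold.

- **(A1)** The Lichnerowicz operator of $g_R$ is non-negative.
- **(A2)** We have $|Rm|\le C$, $\operatorname{inj}\ge1/C$ and $\operatorname{vol}(X)\le CR^{k-1}$.
- **(A3)** $X$ contains a region $\{y\in\mathbb R^{k-1}:|y|\le\frac54R\}\times\mathbb R/\beta\mathbb Z$ on which, for every $j\ge0$,
$$R^j\sup\big|\partial^j\big(g_R-|dy|^2-d\tau^2\big)\big|\longrightarrow0\qquad(R\to\infty).$$
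- **(A4)** A fixed finite group $V\subset O(k-1)$ without non-zero fixed vectors acts isometrically on $X$. On the region in (A3) it acts by $(y,\tau)\mapsto(vy,\tau)$.

We obtain such families from a uniform version of Yau's estimates. We say that a family of Kähler manifolds has *bounded geometry* if every point is the centre of a holomorphic chart of fixed size in which the metric is uniformly positive and uniformly bounded in $C^\infty$.

**Lemma 3.1.** *Let $(X,\omega_0)$ range over a family of compact Kähler $m$-folds of bounded geometry. Let $\psi$ be uniformly bounded in $C^\infty$, with $\int(e^\psi-1)\,\omega_0^m=0$. Suppose that each $X$ carries a probability measure $\nu$ with positive density, and that there is a number $\Lambda>0$, which may depend on $X$, such that*
$$|e^\psi-1|\,d\mathrm{vol}\le C\Lambda\,d\nu,\qquad \inf_{c\in\mathbb R}\|u-c\|^2_{L^3(\nu)}\le\frac C\Lambda\int_X|du|^2\,d\mathrm{vol} \tag{3.1}$$
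*for all functions $u$. Then the solutions of*
$$(\omega_0+i\partial\bar\partial\phi)^m=e^\psi\omega_0^m,\qquad\int_X\phi\,d\nu=0$$
*are uniformly bounded in $C^\infty$, and $\omega_0+i\partial\bar\partial\phi$ is uniformly equivalent to $\omega_0$.*

*Proof.* The solution exists and is unique by [20]. Multiplying the equation by $\phi|\phi|^{p-2}$ and integrating by parts gives, for $p\ge2$,
$$\int\big|d\big(\phi|\phi|^{p/2-1}\big)\big|^2d\mathrm{vol}\le Cp\int|\phi|^{p-1}|e^\psi-1|\,d\mathrm{vol}\le Cp\Lambda\int|\phi|^{p-1}d\nu .$$
In (3.1) we may take $c$ to be the $\nu$-mean of $u$, after enlarging $C$. With norms taken in $L^p(\nu)$, it follows that
$$\|\phi\|_3^2\le C\|\phi\|_1,\qquad\|\phi\|^p_{3p/2}\le Cp\,\big(\|\phi\|_p^{p-1}+\|\phi\|_p^p\big).$$
Moser iteration gives $\sup|\phi|\le C$. Yau's second order estimate depends only on this bound, on $\|\psi\|_{C^2}$ and on the curvature of $\omega_0$. It gives the uniform equivalence of the metrics. The higher estimates follow from the local third order estimate and Schauder theory (see [18], [20]). Q.E.D.

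**Remark.** Suppose that the equation lifts to a Euclidean ball of radius comparable to $R$, on which $\omega_0$ is flat and $\psi$ is a constant of size $O(R^{-2})$. Then on a smaller concentric ball we have
$$|\partial^j\phi|\le C_jR^{-j}. \tag{3.2}$$
Indeed, $R^{-2}\phi(R\,\cdot)$ is $O(R^{-2})$ and solves a uniformly elliptic Monge–Ampère equation on a fixed ball. The local estimates bound all its derivatives. We may therefore read the equation as a linear one, with coefficients bounded in $C^\infty$ and right-hand side $O(R^{-2})$. The Schauder estimates give (3.2).

**Theorem 3.2.** *For every $\beta>0$ there exist admissible families with period $\beta$*

*(i) on a K3 surface,*

*(ii) on an Enriques surface,*

*(iii) on a simply connected Calabi–Yau threefold with holonomy $SU(3)$.*

*Proof.* In each case a finite cover will carry a parallel spinor, so that (A1) holds by [8].

(i) Consider the torus $T^4=(\mathbb R/8R\mathbb Z)^3\times\mathbb R/\beta\mathbb Z$ with the complex coordinates $z_1=y_1+iy_2$, $z_2=y_3+i\tau$, and the involution
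$$\iota(y,\tau)=(4R-y_1,\;4R-y_2,\;4R-y_3,\;-\tau).$$
Its 16 fixed points are given by $y_j=\pm2R$, $\tau\in\{0,\beta/2\}$. Let $X$ be the Kummer resolution of $T^4/\iota$.

By cutting off the potential of a small Eguchi–Hanson metric, we fix a $U(2)$-invariant Kähler form on the resolution of $\mathbb C^2/\pm1$ that is flat for $|z|\ge\beta/8$. Inserting it at the 16 points gives a Kähler form $\omega_0$ of bounded geometry. Let $Z$ be the union of the 16 regions $|z|\le\beta/5$. Define $e^\psi\omega_0^2$ to be the multiple of the volume form of $dz_1\wedge dz_2$ with the same total volume as $\omega_0^2$. Outside $Z$ the function $\psi$ is a constant of size $O(R^{-3})$.

Let $\nu$ be the normalization of $(\mathbf 1_Z+R^{-3})\,d\mathrm{vol}$ and put $\Lambda=1$. The first inequality in (3.1) is clear. To prove the second, extend a function $u$ from the flat part of $X$ to a function $\tilde u$ on $T^4$ with $\|d\tilde u\|_2\le C\|du\|_2$. This is possible because the collars $\beta/8\le|z|\le\beta/5$ are fixed. Let $c$ be the mean of $\tilde u$. Rescaling the variables $y$ by $R$, we get
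$$\Big(R^{-3}\int_{T^4}|\tilde u-c|^3\Big)^{2/3}\le CR^{-1}\int_X|du|^2 .$$
The average $u_0(y)$ of $\tilde u$ over the circle satisfies the scale-invariant three-dimensional inequality $\|u_0-c\|_{L^6}\le C\|du\|_2$. The Sobolev–Poincaré inequality on fixed neighbourhoods of the components of $Z$ then gives $\|u-c\|_{L^3(Z)}\le C\|du\|_2$. This proves (3.1).

Lemma 3.1 yields Ricci-flat forms $\omega_0+i\partial\bar\partial\phi$ satisfying (A2). The estimate (3.2) holds at distance at least $R/4$ from $Z$, and it implies (A3).

By uniqueness, $\phi$ is invariant under every holomorphic or antiholomorphic isometry of $T^4$ commuting with $\iota$. The maps $(z_1,z_2)\mapsto(-z_1,z_2)$ and $z\mapsto-\bar z$ therefore generate a group $V$ as in (A4).

(ii) The involution $\kappa(z_1,z_2)=(-z_1,z_2+4R)$ commutes with $\iota$ and with $V$. Neither $\kappa$ nor $\kappa\iota$ has a fixed point on $T^4$. Hence $\kappa$ acts freely, holomorphically and isometrically on the surface in (i), and the quotient is an Enriques surface. The region in (A3) is disjoint from its image, so the conditions pass to the quotient.

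(iii) Consider $T^6=(\mathbb R/8R\mathbb Z)^5\times\mathbb R/\beta\mathbb Z$ with $z_1=y_1+iy_2$, $z_2=y_3+iy_4$, $z_3=y_5+i\tau$. With $c_0=4R(1+i)$, put
$$\iota_1(z)=(c_0-z_1,\;z_2,\;4R-z_3),\qquad\iota_2(z)=(z_1,\;c_0-z_2,\;-z_3).$$
These involutions commute, and $\iota_1\iota_2$ acts freely. Their fixed sets are at distance $2R$ from each other. The singular set of the quotient consists of disjoint 2-tori with transversal $\mathbb C^2/\pm1$. Let $X$ be its crepant resolution (compare [16]).

The orbifold fundamental group is generated by lifts of $\iota_1$ and $\iota_2$ that have fixed points in $\mathbb C^3$. Hence the quotient is simply connected by [3], and so is $X$. Any Ricci-flat Kähler metric on the threefold $X$ therefore has holonomy $SU(3)$.

In the K3 surface of (i), the eight regions $\{|y-y_*|<R\}$ around the points $y_*=(\pm2R,\pm2R,\pm2R)$ are identified with one another by half-period translations. Denote this region by $U$. In coordinates centred at $y_*$, the function $\phi|_U$ is invariant under sign changes of either complex coordinate and under conjugation.

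The threefold $X$ is the union of a flat part and of disjoint copies of $U\times T^2$. On each copy we use the form
$$\omega_0+i\partial\bar\partial(\vartheta\phi)+\omega_{T^2},$$
where $\vartheta$ is a function of $|y-y_*|/R$ equal to 1 on $[0,\frac12]$ and to 0 on $[\frac34,\infty)$. By (3.2), for large $R$ we obtain a Kähler form of bounded geometry on $X$, and its Ricci potential satisfies $\psi=O(R^{-2})$. The metric is invariant under the group $V$ generated by the sign changes of $z_1$ and of $z_2$ and by $z\mapsto-\bar z$.

We apply Lemma 3.1 to this form, with $\nu$ the normalized volume and $\Lambda=R^3$. Since the volume is comparable to $R^5$, the first inequality in (3.1) holds. For the second, we extend $u$ from the complement of the tubes of radius $\beta/8$ about the exceptional set to $T^6$, using a fixed extension operator in the transversal directions. Rescaling gives
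$$\Big(R^{-5}\int_{T^6}|\tilde u-c|^3\Big)^{2/3}\le CR^{-3}\int_X|du|^2 .$$
Now divide the tubes of radius $\beta/5$ into cells of bounded size and apply the Sobolev inequality in each cell. Summing, we bound the $L^3$-norm of $u-c$ on the tubes by a constant times its $L^3$-norm on their collars, plus $C\|du\|_2$. The last term contributes $CR^{-10/3}\|du\|_2^2$ to the left side of (3.1). Thus (3.1) holds.

Lemma 3.1 gives (A2), and uniqueness gives (A4). The background form is flat on $\{|y|\le\frac32R\}$, so (3.2) gives (A3). Q.E.D.

## 4. An estimate on the product $\mathbb R^d\times X$

Let $(X,g_R)$ be admissible, let $N=\mathbb R^d\times X$, and put $\varrho=(1+|x|^2/R^2)^{1/2}$. We need no information on the kernel of the Lichnerowicz operator of $X$. The price is a power of $R$ in the following estimate.

**Lemma 4.1.** *Let $d\ge3$. The operator $L_N$ has a right inverse $L_N^{-1}$, commuting with $O(d)\times V$, such that $|b|_{0,1}\le\varrho^{-s}$ implies*
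$$|L_N^{-1}b|_{2,1}\le CR^{(k+3)/2}\cdot\begin{cases}\varrho^{\,2-s}&\text{if }2<s<d,\\ \varrho^{\,2-d}&\text{if }s>d.\end{cases}$$
*Moreover, a solution of $L_Nh=0$ that tends to zero at infinity vanishes.*

*Proof.* We have $L_N=\Delta_x+L^X$, where $L^X$ acts on sections of $S^2(\mathbb R^d\oplus T^*X)$ over $X$. It is the rough Laplacian on functions and on 1-forms, and the Lichnerowicz operator on $S^2T^*X$. Hence $L^X\ge0$ by (A1).

For $t\le1$, the maximum principle and (A2) give $\|e^{-tL^X}u\|_\infty\le C\|u\|_\infty$. For $t\ge1$, the local parabolic estimates give
$$\|e^{-tL^X}u\|_\infty\le C\|e^{-(t-1)L^X}u\|_2\le C\|u\|_2\le CR^{(k-1)/2}\|u\|_\infty .$$
Define
$$L_N^{-1}b=\int_0^\infty e^{-t\Delta_x}e^{-tL^X}b\;dt .$$
Its pointwise norm is at most $CR^{(k-1)/2}$ times the Newtonian potential of $\varrho^{-s}$ on $\mathbb R^d$. In the two cases this potential is bounded by $CR^2\varrho^{2-s}$ and $CR^2\varrho^{2-d}$, respectively. The Schauder estimates on unit balls prove the first statement.

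If $L_Nh=0$, then $x\mapsto\int_X|h(x,\cdot)|^2$ is subharmonic on $\mathbb R^d$. This proves the second statement. Q.E.D.

## 5. Construction of the instantons

Fix $d\ge5$ and $k\ge4$, and put $q=d+k-2$. Let $(X,g_R)$ be an admissible family with period $\beta=4\pi/(q-1)$. The group $G=O(d)\times V$ fixes no non-zero vector of $\mathbb R^d\times\mathbb R^{k-1}=\mathbb R^{q+1}$.

On the region of $N$ given by (A3) we put $r=(|x|^2+|y|^2)^{1/2}$. Using polar coordinates in $\mathbb R^{q+1}$ and the coordinate $\tau$, we identify the subsets $\{2\le r\le R\}$ of $N$ and of $S$. Let
$$M=\{r\le R\}_S\;\cup\;\big(N\setminus\{r<2\}\big).$$
Thus $M$ arises from $N$ by a surgery on the circle $\{x=0,\,y=0\}$.

We choose three cut-off functions. The functions $\chi$ and $\zeta$ depend only on $r/R$, and $\eta$ depends only on $r$:

- $\chi=1$ for $r\le\frac34R$ and $\chi=0$ for $r\ge\frac78R$;
- $\zeta=1$ for $r\le\frac12R$ and $\zeta=0$ for $r\ge\frac34R$;
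- $\eta=0$ for $r\le2$ and $\eta=1$ for $r\ge3$.

With $g_0=|dx|^2+|dy|^2+d\tau^2$, we define a $G$-invariant metric on $M$ by
$$g=\begin{cases}g_S+\eta\,(g_N-g_0)&\text{for }r\le3,\\ g_N+\chi\,(g_S-g_0)&\text{elsewhere.}\end{cases}$$
By (A3) and the formula for $g_S$, we have for every $j$
$$|g-g_S|_{j,r}=o(1)\quad(r\le R),\qquad|g-g_N|_{j,r}\le Cr^{1-q}\quad(2\le r\le R). \tag{5.1}$$
Here and below, $o(1)$ tends to zero uniformly as $R\to\infty$.

We solve $\Phi_g(h)=0$ as a coupled system on $S$ and on $N$, in the manner of the inner–outer gluing method (see, e.g., [9]). We use the exponents
$$\theta=k+\frac32,\qquad\sigma=\frac{k+4}2 .$$
They satisfy
$$\theta<q-1,\qquad2\sigma=\theta+\frac52\le q+1,\qquad\sigma\ge4, \tag{5.2}$$
where the first two inequalities use $d\ge5$.

Let $\mathcal B$ be the Banach space of pairs $b=(b_1,b_2)$ of $G$-invariant symmetric 2-tensors on $S$ and on $N$, with the norm
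$$\|b\|=\sup_S\,r^{\theta+2}|b_1|_{0,r}+\sup_N\,R^{\theta+2}\varrho^{9/2}|b_2|_{0,1}.$$
For $b\in\mathcal B$ we put
$$h_1=L_S^{-1}b_1,\qquad h_2=L_N^{-1}\big(b_2-[L_S,\chi]h_1\big),\qquad u=\chi h_1,\qquad v=\eta h_2 .$$
The commutator is supported in $\{\frac34R\le r\le\frac78R\}$, where it has size at most $CR^{-\theta-2}\|b\|$. Theorem 2.4 and Lemma 4.1 give
$$|h_1|_{2,r}\le C\|b\|\,r^{-\theta},\qquad|h_2|_{2,1}\le C\|b\|\,R^{-\sigma}\varrho^{-5/2}. \tag{5.3}$$

Since $L_Su+\eta L_Nh_2=\chi b_1+\eta b_2$, we have
$$\Phi_g(u+v)=\chi b_1+\eta b_2+\mathcal E(b),$$
where $\mathcal E=\mathcal E_1+\dots+\mathcal E_5$ and
$$\mathcal E_1=2\,Ric(g),\qquad\mathcal E_2=(L_g-L_S)u,\qquad\mathcal E_3=L_gv-\eta L_Nh_2,$$
$$\mathcal E_4=Q(u),\qquad\mathcal E_5=Q(u+v)-Q(u).$$
We have $\chi\zeta=\zeta$ and $\eta(1-\zeta)=1-\zeta$. Therefore every fixed point of
$$\mathcal T(b)=-\big(\zeta\,\mathcal E(b),\;(1-\zeta)\,\mathcal E(b)\big)$$
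gives a solution of $\Phi_g(u+v)=0$.

**Lemma 5.1.** *On a ball in $\mathcal B$ whose radius does not depend on $R$, we have*
$$\|\mathcal T(0)\|=o(1),\qquad\|D\mathcal T_b\|\le o(1)+C\|b\| .$$

*Proof.* By (1.3), the contribution of a term $\mathcal E_i$ to the norm is at most a constant times
$$\sup_{r\le R}\,r^{\theta+2}|\mathcal E_i|_{0,r}+\sup_{M\setminus\{r\le R\}}R^{\theta+2}\varrho^{9/2}|\mathcal E_i|_{0,1}.$$
The second supremum vanishes for $i\le4$. By (1.3) and (5.2), the first one can also be estimated by means of $r^{2\sigma}|\mathcal E_i|_{0,1}$.

*The term $\mathcal E_1$.* On $\{r\le3\}$ it is $o(1)$. On $\{3\le r\le\frac34R\}$ we have $g=g_0+(g_N-g_0)+(g_S-g_0)$. The metrics $g_0$, $g_N$ and $g_S$ are Ricci-flat, so $Ric(g)$ is a second difference of the Ricci operator. Hence
$$|Ric(g)|_{0,r}\le Cr^{-2}\,|g_N-g_0|_{2,r}\,|g_S-g_0|_{2,r}=o(1)\,r^{-q-1}.$$
On $\{\frac34R\le r\le R\}$ it is $O(R^{-q-1})$ by (5.1). Since $\theta<q-1$, it follows that $\|\mathcal T(0)\|=o(1)$.

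*The linear terms.* By (5.1) and (5.3),
$$r^{\theta+2}|\mathcal E_2|_{0,r}\le o(1)\|b\|,\qquad r^{2\sigma}|\mathcal E_3|_{0,1}\le Cr^{2\sigma+1-q}R^{-\sigma}\|b\|\le CR^{-2}\|b\| .$$
The second estimate includes the derivatives of $\eta$, which are supported in $\{2\le r\le3\}$.

*The non-linear terms.* We differentiate in a direction of norm one in $\mathcal B$. Applying (1.2) with $\rho=r$, we get
$$|D\mathcal E_4|_{0,r}\le C\|b\|\,r^{-2\theta-2}.$$
For $\mathcal E_5$ we apply (1.2) with $\rho=1$. Its derivatives with respect to $u$ and $v$ have norms at most $C|v|_{2,1}$ and $C(|u|_{2,1}+|v|_{2,1})$, respectively. Where $r\le\frac54R$, we obtain from (5.3) that
$$r^{2\sigma}|D\mathcal E_5|_{0,1}\le C\|b\|\,\big(r^{5/2}R^{-\sigma}+r^{2\sigma}R^{-2\sigma}\big)\le C\|b\| .$$
Outside $\{r\le R\}$ we have $u=0$, and
$$|D\mathcal E_5|_{0,1}\le C\|b\|\,R^{-2\sigma}\varrho^{-5}\le C\|b\|\,R^{-\theta-2}\varrho^{-9/2}.$$
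Q.E.D.

**Theorem 5.2.** *Let $d\ge5$ and let $(X,g_R)$ be an admissible family of dimension $k$ with period $4\pi/(d+k-3)$. For all sufficiently large $R$, the manifold $M$ carries a complete $O(d)$-invariant Ricci-flat metric $\tilde g$ that satisfies (0.1) and has restricted holonomy $SO(d+k)$.*

*Proof.* By Lemma 5.1, for large $R$ the map $\mathcal T$ is a contraction of a small ball in $\mathcal B$. Its fixed point has norm $o(1)$. The tensor $h=u+v$ is $G$-invariant, and (5.3) gives
$$\sup_M|h|_{2,1}=o(1),\qquad|h|_{2,1}=O(|x|^{-5/2}).$$
Thus $\tilde g=g+h$ is a complete metric. It is smooth by elliptic regularity and Ricci-flat by Lemma 1.1.

On $\{r\le2\}$ the metrics $\tilde g$ converge in $C^2$ to $g_S$. For large $R$ their curvature operators are therefore invertible there. By the Ambrose–Singer theorem, the holonomy algebra is $\mathfrak{so}(d+k)$.

It remains to improve the decay. We now fix $R$. Let $\hat h$ be a tensor on $N$ that agrees with $h$ for large $|x|$, and suppose that $|\hat h|_{2,1}=O(|x|^{-s})$ with $s>2$. Near infinity we have $L_N\hat h=-Q(\hat h)$, so $|L_N\hat h|_{0,1}=O(|x|^{-2s})$. By Lemma 4.1, $\hat h=L_N^{-1}L_N\hat h$.

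If $2s<d$, the rate therefore improves to $2s-2$. If $2s>d$, we obtain the rate $d-2$. The case $2s=d$ is avoided by decreasing $s$ slightly. Starting from $s=\frac52$, we reach $d-2$ after finitely many steps. The Schauder estimates give the same rate for all derivatives. Q.E.D.

Combining Theorems 3.2 and 5.2, we obtain our main result.

**Theorem 5.3.** *For every $d\ge5$ there exist Ricci-flat Kähler metrics on a K3 surface, on an Enriques surface and on a simply connected Calabi–Yau threefold $X$ such that $\mathbb R^d\times X$ has an $O(d)$-invariant instanton $M$ with holonomy $SO(d+\dim X)$. In the first and the third case, $M$ is simply connected and is not spin.*

*Proof.* Only the last statement remains to be proved. The complement of the circle in $N$ is simply connected, and so is $M$ by van Kampen's theorem.

A spin structure on $M$ would restrict to the unique spin structure on this complement, which is induced by the special unitary structure of $X$. Along a circle $\{x,y=\text{const}\}$, the coordinate frame is homotopic to a special unitary frame. It therefore lifts to a closed loop in the spin bundle. In $M$, however, this circle bounds a disc in $\Sigma\times\{\text{point}\}$. The coordinate frame makes one full turn relative to a trivialization over the disc, so it does not lift. This is a contradiction. Q.E.D.

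As in Witten's example, the equator of the instanton has the same energy as the vacuum.

**Corollary 5.4.** *The fixed point set $M_0\subset M$ of the reflection $x_1\mapsto-x_1$ is a complete scalar-flat manifold asymptotic to $\mathbb R^{d-1}\times X$. Its mass is zero.*

*Proof.* The hypersurface $M_0$ is totally geodesic, hence scalar-flat by the Gauss equation. Let $h$ be the difference between its metric and the product metric. Up to a constant factor, the mass is the limit as $t\to\infty$ of the flux of $\operatorname{div}h-d\operatorname{tr}h$ through $\{|x|=t\}$.

This limit exists, because the quadratic terms in the scalar curvature are $O(|x|^{4-2d})$ and hence integrable over $\mathbb R^{d-1}$. We average the flux over $[t,2t]$ against a rescaled bump function and integrate by parts. The result is $O(t^{d-1}\cdot t^{-2}\cdot t^{2-d})=O(t^{-1})$. Q.E.D.

**Remark 1.** For simply connected $X$, the manifold $M_0$ is not spin, by the argument in Theorem 5.3. This agrees with the rigidity statement in [6]. The instantons are thus solutions of pure gravity, and they do not contradict the stability of supersymmetric vacua. They cap off one circle of $X$ and not the whole of $X$.

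**Remark 2.** The theorem concerns symmetric metrics on $X$ close to a collapse of codimension one. We make no claim for arbitrary Calabi–Yau metrics, and we do not determine the number of negative modes. The dimensions $d=3,4$ also remain open. There the inequalities (5.2) fail, and the quadratic terms no longer decay fast enough for Lemma 4.1.
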